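\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xspace}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ecc}{\textsc{Edge Clique Cover}\xspace}
\newcommand{\collapse}{$\mathrm{NP}\subseteq\mathrm{coNP}/\mathrm{poly}$\xspace}
\newcommand{\Efree}{E^{\mathrm{free}}}
\newcommand{\Eimp}{E^{\mathrm{imp}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}

\title{\ecc with $k$ cliques is as hard as\\ 3-SAT with $2^k$ clauses, and no harder}
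\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\ecc (ECC) asks whether $k$ cliques suffice to cover all edges of a graph. Cygan, Pilipczuk and Pilipczuk reduced 3-SAT to ECC with a logarithmic number of cliques. We determine the best possible number up to a second-order term. A formula with $m$ clauses reduces in polynomial time to an instance with $k=\log_2 m+O(\log\log m)$, and conversely every instance of ECC reduces in polynomial time to a formula with $O(k^2 2^k)$ clauses. Hence the leading constant $1$ is optimal unless $\mathrm{P}=\mathrm{NP}$, and ECC has a $2^{2^{(1-\varepsilon)k}}\mathrm{poly}(|V|)$ time algorithm for some $\varepsilon>0$ if and only if the Satisfiability Hypothesis fails. The reductions also give a kernel with $O(k^{3/2}2^{k/2})$ vertices and, assuming $\mathrm{NP}\not\subseteq\mathrm{coNP}/\mathrm{poly}$, the exact exponential trade-off between the number of vertices of a kernel and its parameter. Finally, we solve ECC in time $2^{O(2^k/\sqrt{k})}+\mathrm{poly}(|V|)$, improving on the $2^{O(k2^k)}$ brute-force bound.
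\end{abstract}

\section{Introduction}

Once a parameterized problem is known to be solvable in time $f(k)|x|^{O(1)}$, two quantitative questions remain. The first is how slowly $f$ can grow. The second is how small a \emph{kernel} can be, that is, an equivalent instance computed in polynomial time whose size is bounded in terms of $k$. Lower bounds for both usually come from a reduction from 3-SAT, and the parameter of the resulting instance is usually estimated only up to a constant factor. When $f$ is double-exponential this leaves a lot undecided: doubling the parameter squares the exponent of the running time.

For a long time such reductions were combined with the \emph{Exponential Time Hypothesis} (ETH)~\cite{ipz}. In October 2026, manuscripts by OpenAI and by Anthropic reported slightly subexponential algorithms for 3-SAT, which refute ETH; see~\cite{after-eth,sh,molter} for accounts. These algorithms do not affect the older \emph{Satisfiability Hypothesis} (SH) of Stearns and Hunt~\cite{stearns-hunt}. In an equivalent form~\cite{sh}, SH says that there is no $\varepsilon>0$ for which 3-SAT with $m$ clauses can be solved in time $2^{O(m^{1-\varepsilon})}$. Our three theorems are unconditional, and none of their corollaries assumes ETH.

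We study the best-known example of a problem with a double-exponential dependence on its natural parameter.

\medskip
\noindent\fbox{\begin{minipage}{0.95\textwidth}
\ecc\\
\textbf{Input:} A graph $G$ and an integer $k$.\\
\textbf{Question:} Are there at most $k$ cliques in $G$ such that every edge has both endpoints in one of them?
\end{minipage}}
\medskip

Equivalently, if $G$ has no isolated vertices, one asks whether it is the intersection graph of nonempty subsets of a $k$-element set~\cite{egp}. Gramm et al.~\cite{gramm} gave a kernel with $2^k$ vertices. Trying all assignments of subsets to these vertices takes time $2^{O(k2^k)}$, and we are not aware of a better bound in the literature. Cygan et al.~\cite{ckppw} showed that a polynomial kernel would imply \collapse. Cygan, Pilipczuk and Pilipczuk~\cite{cpp} then reduced 3-SAT with $n$ variables and $m$ clauses to \ecc with $O(n+m)$ vertices and $k=O(\log n)$. They concluded that a $2^{2^{o(k)}}|V(G)|^{O(1)}$ time algorithm would violate ETH, and they excluded kernels of size $2^{o(k)}$. Chandran, Issac and Karrenbauer~\cite{cik} proved analogous bounds for \textsc{Biclique Cover}. The budget in the arXiv version of~\cite{cpp} is $28\log n+36\log m+O(1)$, so the constant in the top exponent was left far from determined. (All logarithms are binary.) The recent accounts~\cite{fgss,after-eth} quote the lower bound in the same form.

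Our main result is a reduction with leading constant $1$. It has an additional parameter $w$ that trades cliques for vertices.

\begin{theorem}\label{thm:forward}
Given a 3-CNF formula with $m\ge4$ clauses and an integer $1\le w\le m$, one can compute in polynomial time an equivalent \ecc instance $(G,k)$ with
\[
k\le\log m+O(\log\log m+w)\qquad\text{and}\qquad |V(G)|=O\Big(\frac{m\log m}{w}+w\Big).
\]
\end{theorem}

For $w=1$ we get $k\le\log m+O(\log\log m)$. If $w$ is a small constant multiple of $\log m$, we keep the linear number of vertices of~\cite{cpp} and get $k\le(1+\varepsilon)\log m$, for any fixed $\varepsilon>0$ and large $m$. We complement Theorem~\ref{thm:forward} with a reduction in the opposite direction. Note that the obvious encoding of the $2^k$-vertex kernel has about $4^k$ constraints.

\begin{theorem}\label{thm:backward}
Given an \ecc instance $(G,k)$ with $k\ge1$, one can compute in polynomial time an equivalent 3-CNF formula with $O(k^2 2^k)$ clauses.
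\end{theorem}

Composing either theorem with an algorithm for its target problem yields the following.

\begin{corollary}\label{cor:time}
The infimum of the reals $c>0$ for which \ecc is solvable in time $2^{O(2^{ck})}|V(G)|^{O(1)}$ equals the infimum of the reals $c>0$ for which 3-SAT is solvable in time $2^{O(m^c)}$. In particular, \ecc has a $2^{O(2^{(1-\varepsilon)k})}|V(G)|^{O(1)}$ time algorithm for some $\varepsilon>0$ if and only if SH fails.
\end{corollary}

Similarly, the choice $w=\lceil\sqrt m\rceil$ shows that SH excludes the running time $2^{O(|V(G)|^{2-\varepsilon})}$. This matches dynamic programming over sets of edges.

For the next two corollaries we need a theorem of Dell and van Melkebeek~\cite{dvm}. In an \emph{oracle communication protocol}, a polynomial-time player who holds the input exchanges messages with a computationally unbounded oracle who does not, and then has to decide the instance. The \emph{cost} is the number of bits sent by the player. Unless \collapse, 3-SAT on $n$ variables has no protocol of cost $O(n^{3-\varepsilon})$ for any $\varepsilon>0$.

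After removing repeated clauses we have $m=O(n^3)$, so Theorem~\ref{thm:forward} gives $k\le3\log n+O(\log\log n)$. Both this bound and the one in terms of $m$ are optimal up to the second-order term.

\begin{corollary}\label{cor:optimal}
Unless $\mathrm{P}=\mathrm{NP}$, no polynomial-time reduction from 3-SAT to \ecc achieves $k\le\log m-3\log\log m$ for all large $m$. Unless \collapse, none achieves $k\le(3-\varepsilon)\log n+O(1)$ for a fixed $\varepsilon>0$.
\end{corollary}
\begin{proof}
Follow the hypothetical reduction with Theorem~\ref{thm:backward}. In the first case we obtain an equivalent formula with $O(m/\log m)$ clauses, and iterating solves 3-SAT in polynomial time. In the second case we obtain an equivalent formula with $n^{3-\varepsilon+o(1)}$ bits, which the player can send to the oracle.
\end{proof}

We also settle the exponential size of kernels. For $\alpha,\beta\ge0$, an \emph{$(\alpha,\beta)$-kernel} is a polynomial-time algorithm that maps $(G,k)$ to an equivalent instance $(G',k')$ with $|V(G')|\le2^{\alpha k}k^{O(1)}$ and $k'\le2^{\beta k}k^{O(1)}$.

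\begin{corollary}\label{cor:kernel}
\ecc has a kernel with $O(k^{3/2}2^{k/2})$ vertices, and it has an $(\alpha,\beta)$-kernel whenever $\alpha\ge1/2$ and $\alpha+\beta\ge1$. Unless \collapse, it has no $(\alpha,\beta)$-kernel for any other pair $(\alpha,\beta)$, and no polynomial-time compression to $O((2-\varepsilon)^k)$ bits into any language.
\end{corollary}
\begin{proof}
For the upper bounds, apply Theorem~\ref{thm:backward} to get a formula with $m=O(k^22^k)$ clauses, and then apply Theorem~\ref{thm:forward}. The choice $w=\lceil\sqrt{m\log m}\rceil$ gives the first kernel. For $0\le\beta\le1/2$, the choice $w=\lceil m^\beta\rceil$ gives a $(1-\beta,\beta)$-kernel.

For the lower bounds, the player turns an $n$-variable formula into an instance with $2^k\le n^{3+o(1)}$ and applies the hypothetical algorithm. If this is a compression to $O((2-\varepsilon)^k)$ bits or a kernel with $\alpha<1/2$, the output has $n^{3-\Omega(1)}$ bits and can be sent to the oracle.

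Suppose that it is a kernel with $\alpha+\beta<1$, and let $V(G')=\{1,\ldots,p\}$. We use the halving algorithm from learning theory~\cite{littlestone}. The player sends $p$ and $k'$. The oracle maintains a set of candidates, which initially consists of the at most $2^{pk'}$ graphs on $\{1,\ldots,p\}$ whose edges can be covered with $k'$ cliques. In each round it sends the graph formed by the pairs that are edges in at least half of the candidates. If this graph is $G'$, the player says so, and the oracle now knows the instance and solves it. Otherwise the player names a pair on which the two graphs differ, and the oracle discards the candidates that disagree with $G'$ on it, which is at least half of them. If no candidate remains, the answer is negative. There are at most $pk'+1$ rounds, each of cost $O(\log n)$, so the total cost is $n^{3(\alpha+\beta)+o(1)}$.
\end{proof}

Thus the base $2$ in the vertex bound of Gramm et al.\ is optimal among kernels that do not increase the parameter. Among all kernels, the optimal base is $\sqrt2$.

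Our last result improves the running time. It does not use any algorithm for satisfiability.

\begin{theorem}\label{thm:algorithm}
\ecc can be solved deterministically in time $2^{O(2^k/\sqrt k)}+|V(G)|^{O(1)}$.
\end{theorem}

From~\cite{cpp} we take the division of edges into important and free ones, and the use of simplicial vertices to pay for the free edges. In that paper the non-edges follow the structure of the formula, and covering the free edges costs many cliques for each bit of a clause index. We first route the formula through a fixed butterfly-like graph, as is done in constructions of short probabilistically checkable proofs~\cite{ps}. We then show that the complement of this graph can be covered with essentially one clique per bit of a vertex name. The closest result of this kind that we know is due to Ning~\cite{ning}, who recently covered the complements of the $p$-vertex path and cycle with $\log p+O(\log\log p)$ cliques.

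Theorem~\ref{thm:backward} rests on the observation that, in a positive instance, the lattice of unions of closed neighbourhoods has a sparse Hasse diagram. Theorem~\ref{thm:algorithm} combines a fingerprint argument in the style of Kleitman and Winston~\cite{kw} with a graph isomorphism test.

\section{Tight double-exponential lower bound}\label{sec:forward}

In this section we prove Theorem~\ref{thm:forward}. We write $[k]=\{1,\ldots,k\}$ and treat cliques as sets of vertices. The closed neighbourhood of a vertex $v$ is $N[v]$, and $N[X]=\bigcup_{v\in X}N[v]$. The number of ones in a bit string $y$ is $|y|$. Clauses of a 3-CNF formula are nonempty and have at most three literals.

Section~\ref{ss:butterfly} introduces the graph that carries the formula and covers its complement. The instance is built in Section~\ref{ss:construction}. The two directions of the equivalence are proved in Sections~\ref{ss:completeness} and~\ref{ss:soundness}.

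\subsection{Butterfly graph}\label{ss:butterfly}

For an integer $d\ge1$, put $L=2d$ and let $\sigma(1),\ldots,\sigma(L)$ be the sequence
\[
1,\ \ 1,2,\ldots,d-1,d,d-1,\ldots,2,1 .
\]
For all other integers $\ell$ put $\sigma(\ell)=1$. We use the rearrangeability of the Bene\v{s} network in the following form.

\begin{lemma}[\cite{benes,waksman}]\label{lem:benes}
Given a permutation $\pi$ of $\{0,1\}^d$, one can compute in time $2^{O(d)}$ permutations $\pi_1=\mathrm{id},\pi_2,\ldots,\pi_L=\pi$ of $\{0,1\}^d$ such that, for all $2\le\ell\le L$ and all $r$, the strings $\pi_{\ell-1}(r)$ and $\pi_\ell(r)$ agree outside position $\sigma(\ell)$.
\end{lemma}

Fix an integer $2\le b<d$ and let $J=\{b+1,\ldots,d\}$. The elements of $\{0,1\}^d$ are called \emph{rows}. We write a row as $(x,y)$, where $x\in\{0,1\}^b$ is its \emph{head} and $y\in\{0,1\}^J$ is its \emph{tail}. By convention, $y_j=0$ for $j\notin J$.

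\begin{definition}
The vertices of the graph $H$, called \emph{nodes}, are the pairs $(\ell,y)$ with $0\le\ell\le L$ and $y\in\{0,1\}^J$. We call $\ell$ the \emph{layer} of the node. The edges of $H$ join the nodes $(\ell-1,y)$ and $(\ell,y')$ such that $y$ and $y'$ agree outside position $\sigma(\ell)$. Nodes adjacent in $H$ are called \emph{linked}.
\end{definition}

Linked nodes will be nonadjacent in the final instance, so we need to cover the non-edges of $H$ with independent sets of $H$. The following lemma of Alon loses a constant factor, and we will apply it only to a small quotient of $H$.

\begin{lemma}[\cite{alon}]\label{lem:alon}
Fix $\Delta$. Given a graph with $p\ge2$ vertices and maximum degree at most $\Delta$, one can compute in polynomial time $O(\log p)$ independent sets such that every vertex, and every pair of nonadjacent vertices, is contained in one of them.
\end{lemma}
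\begin{proof}
Sample each vertex with probability $1/2$, and keep the sampled vertices that have no sampled neighbour. The result is independent, and it contains a given vertex or nonadjacent pair with probability at least $2^{-2\Delta-2}$. The method of conditional expectations therefore finds an independent set that contains this fraction of the vertices and pairs not yet handled. After $O(\log p)$ rounds none is left.
\end{proof}

In the next proof, the weight of a tail is recorded separately, so that two different tails can be assumed to differ in both directions. This idea goes back to Berger codes~\cite{berger}.

\begin{lemma}\label{lem:butterfly}
One can compute in time $2^{O(d)}$ a family of at most $d+O(\log d)$ independent sets of $H$ such that any two distinct nodes that are not linked lie in a common member.
\end{lemma}
\begin{proof}
For each $j\in J$ we take the set
\[
K_j=\{(\ell,y): y_j\equiv\ell \pmod 2\ \text{ and }\ j\ne\sigma(\ell)\}.
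\]
It is independent: if it contains $(\ell-1,y)$ and $(\ell,y')$, then $y_j\ne y'_j$ and $j\ne\sigma(\ell)$.

Define the \emph{class} of a node $(\ell,y)$ as the tuple $(\ell,\,|y|,\,y_{\sigma(\ell-1)},\,y_{\sigma(\ell)},\,y_{\sigma(\ell+1)})$. Let $\Gamma$ be the graph on the $O(d^2)$ classes in which two classes are adjacent if they contain a pair of linked nodes. The layers of linked nodes differ by exactly one, and the weights of their tails differ by at most one. Hence $\Gamma$ has no loops, and its maximum degree is at most $2\cdot3\cdot8$. We apply Lemma~\ref{lem:alon} to $\Gamma$ and replace each class by its nodes. This gives $O(\log d)$ independent sets of $H$ that handle all pairs of nodes whose classes are equal or nonadjacent.

It remains to consider nodes $(\ell-1,y)$ and $(\ell,y')$ that are not linked but have the same classes as some linked nodes $(\ell-1,\hat y)$ and $(\ell,\hat y')$. Let $I=\{\sigma(\ell-1),\sigma(\ell)\}$. Both classes record the weight of the tail and its bits on $I$. Since $\hat y$ and $\hat y'$ agree outside $\sigma(\ell)$, it follows that $y$ and $y'$ agree on $I\setminus\{\sigma(\ell)\}$ and have the same number of ones outside $I$.

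The nodes are not linked, so $y$ and $y'$ differ somewhere outside $I$. As the numbers of ones are equal, $J\setminus I$ contains both a position with $(y_j,y'_j)=(0,1)$ and a position with $(y_j,y'_j)=(1,0)$. One of them satisfies $y_j\equiv\ell-1$ and $y'_j\equiv\ell\pmod2$. For this $j$ both nodes belong to $K_j$.
\end{proof}

\subsection{Construction}\label{ss:construction}

Let $\Phi$ be the input formula. We use the graph $H$ with
\[
d=\lceil\log m\rceil+4\qquad\text{and}\qquad b=\lceil\log w\rceil+2 .
\]
We first rewrite $\Phi$ as a formula $\Psi$ whose clauses can be placed on the nodes of $H$. Then we add vertices that check these clauses, and finally we cover the free edges.

\subsubsection{Preprocessing of the formula}

As in~\cite{tovey}, we replace the occurrences of each repeated variable by fresh variables and tie these together with a cycle of implications. Now $\Phi$ has at most $4m$ clauses and at most $3m$ variables, and every variable occurs at most three times.

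A \emph{block} is a set of four rows that differ only in their first two bits. There are at least $4m$ blocks. We assign distinct blocks to the clauses and, separately, distinct blocks to the variables. For each occurrence $o$ of a literal, we choose a row $\inn(o)$ in the block of its clause and a row $\out(o)$ in the block of its variable, so that both maps are injective. Let $\pi$ be a permutation of the rows with $\pi(\inn(o))=\out(o)$ for all $o$, and let $\pi_1,\ldots,\pi_L$ be given by Lemma~\ref{lem:benes}.

The formula $\Psi$ has a variable $z_{\ell,r}$ for each $\ell\in[L]$ and each row $r$. It has three kinds of clauses:
\begin{enumerate}
\item[(i)] $\bigvee_{o\in C}z_{1,\inn(o)}$, for each clause $C$ of $\Phi$;
\item[(ii)] $\neg z_{\ell-1,\pi_{\ell-1}(r)}\vee z_{\ell,\pi_\ell(r)}$, for each $2\le\ell\le L$ and each row $r$;
\item[(iii)] $\neg z_{L,\out(o)}\vee\neg z_{L,\out(o')}$, for each two occurrences $o,o'$ of one variable with opposite signs.
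\end{enumerate}

The formulas $\Phi$ and $\Psi$ are equisatisfiable. Given a satisfying assignment of $\Phi$, give each variable $z_{\ell,\pi_\ell(\inn(o))}$ the value of the literal at $o$, and set all other variables to false. Conversely, given a satisfying assignment of $\Psi$, select the occurrences $o$ for which $z_{1,\inn(o)}$ is true. By~(i), every clause of $\Phi$ contains a selected occurrence. By~(ii) and~(iii), no two selected occurrences contradict each other.

\subsubsection{Placing the formula on the butterfly}

Consider a variable $z=z_{\ell,(x,y)}$. Its \emph{left nodes} are the nodes $(\ell-1,y')$, and its \emph{right nodes} are the nodes $(\ell,y')$, where in both cases $y'$ agrees with $y$ outside position $\sigma(\ell)$. Together they are the \emph{nodes of} $z$. Every left node of $z$ is linked to every right node of $z$.

Each clause of $\Psi$ receives a node as its \emph{host}. The rows in a clause of type (i) or (iii) have a common tail $y$, and the host is $(0,y)$ or $(L,y)$, respectively. The host of a clause $\neg z_{\ell-1,(x,y)}\vee z_{\ell,(x',y')}$ of type (ii) is $(\ell-1,y)$. Here $y$ and $y'$ agree outside position $\sigma(\ell)$, so in all three cases the following holds.
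\begin{itemize}
\item[$(\star)$] The host of a clause is a left node of each variable that occurs in it positively, and a right node of each variable that occurs in it negatively.
\end{itemize}

Let $\rho$ be the cyclic shift of a head by one position to the left, and let $s(\ell)=\min(\sigma(\ell),b)-1$. The \emph{track} of a variable $z=z_{\ell,(x,y)}$ is
\[
\tr(z)=\big(\ell\bmod3,\ y_{\sigma(\ell)},\ \rho^{s(\ell)}(x)\big).
\]
The \emph{pattern} of a clause is the set of the tracks of its variables. Let $\cP$ be the set of patterns of the clauses of $\Psi$, and let $T$ be the union of these patterns.

The idea is that one clique will store the values of all variables on one track: it passes through the left side of a true variable and through the right side of a false one. The next lemma says that different variables on a track do not interfere, and that few patterns occur. The shift $\rho$ is needed only for the second property.

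\begin{lemma}\label{lem:tracks}
\begin{enumerate}
\item[(a)] Let $u$ be a node of $z$ and let $v$ be a node of $z'$. If $u$ and $v$ are linked and $\tr(z)=\tr(z')$, then $z=z'$, and one of $u,v$ is a left node of $z$ while the other is a right node.
\item[(b)] We have $|T|=O(w)$ and $|\cP|=O(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), let $u$ lie in layer $\ell-1$ and $v$ in layer $\ell$. The first index of $z$ is $\ell-1$ or $\ell$, and that of $z'$ is $\ell$ or $\ell+1$. They are congruent modulo $3$, so both equal $\ell$. Thus $u$ is a left node of $z$ and $v$ is a right node of $z'$. Since $u$ and $v$ are linked, the tails of the rows of $z$ and $z'$ agree outside position $\sigma(\ell)$. The second component of the track shows that they agree on this position too, and the third shows that the heads are equal.

For (b), there are at most $6\cdot2^b=O(w)$ tracks. We have $s(1)=s(L)=0$, so the tracks in a clause of type (i) or (iii) differ only in the first two bits of the last component. This gives $O(w)$ patterns.

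Now consider a clause $\neg z_{\ell-1,(x,y)}\vee z_{\ell,(x',y')}$. Either $x'=x$, or $\sigma(\ell)\le b$ and $x'$ differs from $x$ exactly on position $\sigma(\ell)=s(\ell)+1$. Hence $\rho^{s(\ell)}(x')$ equals $\rho^{s(\ell)}(x)$ up to the first bit. Moreover, $|s(\ell)-s(\ell-1)|\le1$. So the track of the first variable leaves at most $6$ possibilities for the last component of the track of the second variable, and at most $12$ for the whole track.
\end{proof}

\subsubsection{Testers and guards}

The graph $G$ contains all nodes, a \emph{tester} $t_P$ for each $P\in\cP$, and a \emph{guard} $g_\tau$ for each $\tau\in T$. Exactly the following pairs of these vertices are \emph{nonadjacent}:
\begin{itemize}
\item two linked nodes;
\item two guards;
\item a guard $g_\tau$ and a tester $t_P$ with $\tau\notin P$.
\end{itemize}
The set $\Eimp$ of \emph{important} edges consists of the edges $g_\tau t_P$ with $\tau\in P$, and the edges $vt_P$ such that the node $v$ hosts a clause with pattern $P$. All other edges introduced so far are \emph{free}, and they form the set $\Efree$.

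The guards will force one clique per track and keep $t_P$ out of the cliques of tracks outside $P$. Covering an important edge $vt_P$ then amounts to choosing a literal that satisfies the corresponding clause.

\subsubsection{Covering the free edges}

\begin{lemma}\label{lem:free}
One can compute in polynomial time a family $\cF$ of at most $d+O(\log d+w)$ nonempty cliques of $G$ that covers all edges of $\Efree$ and no edge of $\Eimp$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:butterfly} covers the edges between nodes, and one clique covers the edges between testers. Every other free edge joins a node to a tester or a guard. For each tester or guard $q$ we take two sets. Each consists of $q$ and the nodes joined to $q$ by a free edge, the first set using only even layers and the second only odd layers. Nodes in layers of the same parity are never linked, so both sets are cliques all of whose edges are free. The bound follows from Lemma~\ref{lem:tracks}(b).
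\end{proof}

For each $F\in\cF$ we add to $G$ a simplicial vertex $s_F$ whose neighbourhood is exactly $F$. This completes the graph.

\subsubsection{Budget}

We set $k=|\cF|+|T|$, so that $k\le\log m+O(\log\log m+w)$. There are $(L+1)2^{d-b}=O(m\log m/w)$ nodes, $O(w)$ testers and guards, and $O(\log m+w)$ vertices $s_F$. Since $w\le m$, the total is $O(m\log m/w+w)$. All steps take polynomial time.

\subsection{Completeness}\label{ss:completeness}

\begin{lemma}
If $\Psi$ is satisfiable, then the edges of $G$ can be covered with $k$ cliques.
\end{lemma}
\begin{proof}
The cliques $F\cup\{s_F\}$ for $F\in\cF$ cover all edges outside $\Eimp$. Fix a satisfying assignment. For $\tau\in T$, let $D_\tau$ consist of the guard $g_\tau$, the testers $t_P$ with $\tau\in P$, and the hosts of the clauses that contain a true literal of a variable with track $\tau$.

To see that $D_\tau$ is a clique, we only have to exclude a pair of linked nodes. Suppose that linked nodes $u$ and $v$ belong to $D_\tau$ because of true literals of variables $z$ and $z'$, respectively. By $(\star)$ and Lemma~\ref{lem:tracks}(a), we have $z=z'$, and one of $u,v$ is a left node of $z$ while the other is a right node. By $(\star)$ again, the two literals have opposite signs. They cannot both be true.

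The clique $D_\tau$ covers all edges $g_\tau t_P$. If $v$ hosts a clause with pattern $P$, this clause has a true literal, whose variable has some track $\tau\in P$. Then $D_\tau$ covers $vt_P$. Hence these $|T|$ cliques cover $\Eimp$.
\end{proof}

\subsection{Soundness}\label{ss:soundness}

\begin{lemma}
If the edges of $G$ can be covered with at most $k$ cliques, then $\Psi$ is satisfiable.
\end{lemma}
\begin{proof}
The vertices $s_F$ are pairwise nonadjacent and not isolated, so at least $|\cF|$ cliques of the cover contain one of them. A clique containing $s_F$ is a subset of $F\cup\{s_F\}$ and covers no important edge. Therefore at most $|T|$ cliques cover important edges. The $|T|$ guards are pairwise nonadjacent, and each is incident to an important edge. It follows that $\Eimp$ is covered by cliques $D_\tau$, $\tau\in T$, with $g_\tau\in D_\tau$.

Set a variable $z$ that occurs in $\Psi$ to true if and only if $D_{\tr(z)}$ contains a left node of $z$. Consider a clause with host $v$ and pattern $P$. The important edge $vt_P$ is covered by some $D_\tau$. Then $t_P$ is adjacent to $g_\tau$, so $\tau\in P$, and the clause contains a variable $z$ with track $\tau$.

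If $z$ occurs positively, then $v$ is a left node of $z$ by $(\star)$, so $z$ is true. If $z$ occurs negatively, then $v$ is a right node of $z$. It is linked to all left nodes of $z$, so none of them lies in $D_\tau$, and $z$ is false. In both cases the clause is satisfied.
\end{proof}

This completes the proof of Theorem~\ref{thm:forward}.

\section{Reduction to satisfiability}\label{sec:backward}

In this section we prove Theorem~\ref{thm:backward}. We cannot afford one constraint per pair of vertices. Instead we verify all non-edges at once by propagation along a sparse Hasse diagram, and we verify all edges at once by counting.

\subsection{Intersection models}\label{ss:models}

Write $V=V(G)$. A \emph{$k$-model} of $G$ is a map $\phi\colon V\to2^{[k]}$ such that for all $u,v\in V$, including $u=v$,
\[
\phi(u)\cap\phi(v)\ne\emptyset\iff u\in N[v].
\]
We call $\phi(v)$ the \emph{label} of $v$. Labels are nonempty by definition.

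We recall the kernel of Gramm et al.~\cite{gramm} in this language. We may assume $1\le k<|E(G)|$, as other instances are trivial. After deleting isolated vertices, covers with $k$ cliques $C_1,\ldots,C_k$ (possibly empty) correspond to $k$-models through $\phi(v)=\{i:v\in C_i\}$. From now on we ask whether $G$ has a $k$-model. If $N[u]=N[v]$ for some $u\ne v$, deleting $u$ does not change the answer, because $u$ can copy the label of $v$. Once no such pair remains, every model is injective, and we can reject if $|V|>2^k$.

In this section and the next we assume that this polynomial-time preprocessing has been done.

\subsection{Lattice of neighbourhoods}

Let $\cL=\{N[X]:X\subseteq V\}$, ordered by inclusion. Up to complementation, this is the concept lattice~\cite{gw} of the nonadjacency relation. A \emph{cover pair} is a pair $Y\subsetneq Y'$ of members of $\cL$ with no member strictly between them. For a map $\phi\colon V\to2^{[k]}$ and $Y\in\cL$, define
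\[
e_\phi(Y)=\bigcup\{\phi(v):N[v]\subseteq Y\}.
\]
The map $e_\phi$ is monotone with respect to inclusion.

\begin{lemma}\label{lem:lattice}
If $G$ has a $k$-model, then $|\cL|\le2^k$ and there are at most $k2^{k-1}$ cover pairs.
\end{lemma}
\begin{proof}
Let $\phi$ be a $k$-model. For $A\subseteq[k]$ put $\lambda(A)=N[\{v:\phi(v)\subseteq A\}]$. This is a monotone map from $2^{[k]}$ to $\cL$. We claim that $\lambda(e_\phi(Y))=Y$ for all $Y\in\cL$.

The set $Y$ is a union of sets $N[v]$, and each such $v$ satisfies $\phi(v)\subseteq e_\phi(Y)$. Hence $Y\subseteq\lambda(e_\phi(Y))$. For the other inclusion, let $\phi(u)\subseteq e_\phi(Y)$ and $u'\in N[u]$. Then $\phi(u')$ meets $\phi(u)$, so it meets $\phi(v)$ for some $v$ with $N[v]\subseteq Y$. Thus $u'\in N[v]\subseteq Y$, which proves the claim. In particular $\lambda$ is onto, and $|\cL|\le2^k$.

Let $Y\subsetneq Y'$ be a cover pair. Pass from $e_\phi(Y)$ to its superset $e_\phi(Y')$ by adding one element at a time. The images under $\lambda$ form a chain from $Y$ to $Y'$, so they take no other values. Hence $(Y,Y')=(\lambda(A),\lambda(A\cup\{i\}))$ for some $A\subseteq[k]$ and $i\notin A$. There are $k2^{k-1}$ such pairs $(A,i)$.
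\end{proof}

For $v\in V$, let $M_v=N[V\setminus N[v]]\in\cL$. Since $v\notin M_v$, we have
\begin{equation}\label{eq:order}
u\notin N[v]\iff N[u]\subseteq M_v .
\end{equation}

\begin{lemma}\label{lem:check}
A map $\phi\colon V\to2^{[k]}$ is a $k$-model if and only if both of the following hold.
\begin{enumerate}
\item[(A)] There is a map $f\colon\cL\to2^{[k]}$ such that $f(Y)\subseteq f(Y')$ for every cover pair $Y\subsetneq Y'$, and every $v\in V$ satisfies $\phi(v)\subseteq f(N[v])$ and $\phi(v)\cap f(M_v)=\emptyset$.
\item[(B)] The number of pairs $(u,v)\in V^2$ with $\phi(u)\cap\phi(v)=\emptyset$ equals the number of pairs $(u,v)\in V^2$ with $u\notin N[v]$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\phi$ is a model, then (B) is clear. Condition (A) holds with $f=e_\phi$, because by~\eqref{eq:order} the set $e_\phi(M_v)$ is the union of the labels of the vertices outside $N[v]$.

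Conversely, a map $f$ as in (A) is monotone. If $u\notin N[v]$, then $\phi(u)\subseteq f(N[u])\subseteq f(M_v)$ by~\eqref{eq:order}, so $\phi(u)$ and $\phi(v)$ are disjoint. By (B), no other pair has disjoint labels.
\end{proof}

\subsection{Construction}

It suffices to build a Boolean circuit with $O(k^22^k)$ gates of fan-in at most two that is satisfiable if and only if $G$ has a $k$-model. The standard translation then gives a 3-CNF formula with $O(1)$ clauses per gate. If $|V|^2\le2^k$, we take the labels as inputs and check every pair of vertices with $O(k)$ gates. So assume $2^k<|V|^2$. Then time $2^{O(k)}$ is polynomial.

We compute $\cL$ by starting with $\{\emptyset\}$ and, for one vertex $v$ after another, adding the unions of the current sets with $N[v]$. We then compute the cover pairs. As soon as one of the bounds of Lemma~\ref{lem:lattice} is exceeded, we stop and output an unsatisfiable formula. Otherwise we build a circuit with three parts.

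The first part chooses $\phi$. It has an input bit $\chi(A)$ for each $A\subseteq[k]$. The $2^k$ records $(A,\chi(A))$ pass through a Bene\v{s} network whose switch settings are further inputs. By Lemma~\ref{lem:benes} with $d=k$, its $O(k2^k)$ switches can realize any permutation, and each switch costs $O(k)$ gates. We identify the first $|V|$ outputs with the vertices, and require that these records carry the bit $1$ and all others the bit $0$. The sets in the first $|V|$ records define an injective map $\phi$ with image $\chi^{-1}(1)$, and every injective map can be obtained in this way.

The second part takes $f$ as an input and checks (A). It uses $O(k)$ gates for each cover pair and each vertex.

The third part checks (B). Yates's algorithm~\cite{yates} computes all sums $h(B)=\sum_{A\subseteq B}\chi(A)$ with $O(k2^k)$ additions of $O(k)$-bit numbers. The number of ordered pairs with disjoint labels is $\sum_A\chi(A)\,h([k]\setminus A)$. We compute it with $2^k$ more additions and compare it with the required constant.

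Each part has $O(k^22^k)$ gates. All models are injective, so by Lemma~\ref{lem:check} the circuit is satisfiable if and only if $G$ has a $k$-model. This proves Theorem~\ref{thm:backward}.

\section{Faster algorithm}\label{sec:algorithm}

In this section we prove Theorem~\ref{thm:algorithm}. We do not guess which vertex receives which label. We guess only the family of labels, and test whether its intersection graph is isomorphic to $G$. This alone takes time $2^{O(2^k)}$. To save another factor of $\sqrt k$ in the exponent, we show that the labels of a few vertices determine the family up to $O(2^k/\sqrt k)$ bits. We assume that $k$ is larger than a suitable constant, since otherwise the preprocessed instance has constant size.

\subsection{Light sets}

Fix a family $\cS$ of subsets of $[k]$. For $B\subseteq[k]$ and $i\in[k]$, put
\[
\inter(B)=\bigcup\{A\in\cS:A\subseteq B\}\qquad\text{and}\qquad\cQ_i=\{B\subseteq[k]:i\in B\setminus\inter(B)\}.
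\]

\begin{definition}
A set $A\subseteq[k]$ is \emph{light} (for $\cS$) if, for every $i\in A$, at most $k^3$ members of $\cQ_i$ contain $A$. Let $\cU$ be the family of light sets $B$ with $\inter(B)\ne B$.
\end{definition}

It is immediate from the definition that a union of light sets is light.

\begin{lemma}\label{lem:fingerprint}
If $G$ has a $k$-model, then it has a $k$-model $\phi$ and a set $S\subseteq V$ with $|S|\le2^k/k^2$ such that all sets $[k]\setminus\phi(v)$, $v\in V$, are light for $\cS=\{\phi(u):u\in S\}$.
\end{lemma}
\begin{proof}
Choose a model $\phi$ that maximizes $\sum_v|\phi(v)|$. Then
\begin{equation}\label{eq:maximal}
[k]\setminus\phi(v)=\bigcup_{u\notin N[v]}\phi(u)\qquad\text{for all }v\in V,
\end{equation}
because an element that lies neither in $\phi(v)$ nor in this union could be added to $\phi(v)$.

Start with $S=\emptyset$. While some label $\phi(v)$ is not light, add $v$ to $S$. Before such a step, there is an $i\in\phi(v)$ such that more than $k^3$ supersets of $\phi(v)$ belong to $\cQ_i$. All of them leave $\cQ_i$ in this step, and no family $\cQ_j$ ever grows. Initially $\sum_i|\cQ_i|\le k2^k$, so there are at most $2^k/k^2$ steps. At the end all labels are light, and by~\eqref{eq:maximal} so are their complements.
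\end{proof}

The next bound has the same order as Kleitman's bound for union-free families~\cite{kleitman}. We prove it by counting along a random chain, as in Lubell's proof of Sperner's theorem~\cite{lubell}.

\begin{lemma}\label{lem:light}
For every family $\cS$ we have $|\cU|=O(2^k/\sqrt k)$.
\end{lemma}
\begin{proof}
For each $B\in\cU$ fix an element $i(B)\in B\setminus\inter(B)$. A \emph{level} is an integer $t$ with $k/3\le t\le2k/3$. By Hoeffding's inequality, the number of subsets of $[k]$ whose size is not a level is at most $2e^{-k/18}2^k$. It therefore suffices to bound the number $\mu$ of members of $\cU$ whose size is a level.

Let $B_0\subset B_1\subset\cdots\subset B_k$ be a uniformly random maximal chain of subsets of $[k]$, and let $t_0=\lceil k/3\rceil$. Call a level $t$ \emph{marked} if $B_t\in\cU$ and $i(B_t)\in B_{t_0}$. Conditioned on $B_t$ being a given member of $\cU$, the second event has probability $t_0/t\ge1/2$. Hence the expected number of marked levels is at least
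\[
\frac{\mu}{2\binom{k}{\lfloor k/2\rfloor}} .
\]

Suppose that levels $s$ and $t\ge s+6$ are both marked. Then $B_s$ is light, the element $i=i(B_t)$ lies in $B_{t_0}\subseteq B_s$, and $B_t$ is a member of $\cQ_i$ that contains $B_s$. For a given light set $B_s$, this leaves at most $k\cdot k^3$ possibilities for $B_t$. On the other hand, conditioned on $B_s$, the set $B_t$ is uniformly distributed over $\binom{k-s}{t-s}$ sets. Since $t-s\ge6$ and $k-t\ge k/3\ge6$, this number is at least $\binom{k-s}{6}=\Omega(k^6)$. So $s$ and $t$ are both marked with probability $O(k^{-2})$, and the expected number of pairs of marked levels at distance at least $6$ is $O(1)$.

All but at most six marked levels form such a pair with the lowest marked level. Thus the expected number of marked levels is $O(1)$, and $\mu=O\big(\binom{k}{\lfloor k/2\rfloor}\big)=O(2^k/\sqrt k)$.
\end{proof}

\subsection{Enumeration}

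The algorithm tries every set $S\subseteq V$ of size at most $2^k/k^2$ and every map $\psi\colon S\to2^{[k]}$. For each choice it puts $\cS=\{\psi(u):u\in S\}$ and computes the family $\cU$ and the sets
\[
I_v=\bigcup\{\psi(u):u\in S\setminus N[v]\}\qquad(v\in V).
\]
Then, for every subfamily $\cB\subseteq\cU$, it performs the following steps.
\begin{enumerate}
\item Start with the multiset $\{I_v:v\in V\}$. For each $B\in\cB$, remove one copy of $\inter(B)$ and insert $B$. If a required copy is missing, discard $\cB$.
\item Replace each of the resulting $|V|$ sets by its complement in $[k]$.
\item Accept if all these complements are nonempty and their intersection graph is isomorphic to $G$.
\end{enumerate}
If no choice leads to acceptance, the algorithm rejects.

If the algorithm accepts, the isomorphism gives a $k$-model. Conversely, suppose that a $k$-model exists. Take $\phi$ and $S$ from Lemma~\ref{lem:fingerprint}, and let $\psi$ be the restriction of $\phi$ to $S$. The sets $B_v=[k]\setminus\phi(v)$ are distinct and light. Since $u\notin N[v]$ is equivalent to $\phi(u)\subseteq B_v$, we have $I_v=\inter(B_v)$. Let $\cB=\{B_v:v\in V\}\cap\cU$. Every set $B_v$ outside $\cB$ is light and not in $\cU$, so it equals $I_v$. Hence Step~1 produces exactly the family $\{B_v:v\in V\}$, and Step~3 accepts.

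There are at most $(4^k+1)^{2^k/k^2}=2^{O(2^k/k)}$ choices of $(S,\psi)$. By Lemma~\ref{lem:light}, each of them leaves $2^{O(2^k/\sqrt k)}$ choices of $\cB$. Isomorphism of graphs with at most $2^k$ vertices can be tested in time $2^{k^{O(1)}}$ by Babai's quasipolynomial algorithm~\cite{babai}. All other work takes time $2^{O(k)}$ per choice. Together with the preprocessing of Section~\ref{ss:models}, this proves Theorem~\ref{thm:algorithm}.

\section{Conclusions}

We have shown that \ecc with $k$ cliques and 3-SAT with $2^k$ clauses reduce to each other in polynomial time, up to factors polynomial in $k$ in the number of clauses. This fixes the constant in the top exponent of the running time under SH, and the exponential size of kernels under $\mathrm{NP}\not\subseteq\mathrm{coNP}/\mathrm{poly}$.

We have not determined the polynomial factors. The coefficient of $\log\log m$ in the best reduction remains open, and we do not know whether the factor $\sqrt k$ in Theorem~\ref{thm:algorithm} can be improved. The recently reported $2^{O(m/\sqrt{\log m})}$ bound for 3-SAT (see~\cite{after-eth}) does not help directly, since together with Theorem~\ref{thm:backward} it gives only $2^{O(k^{3/2}2^k)}$. It would also be interesting to obtain equally tight bounds for \textsc{Biclique Cover}.

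\begin{thebibliography}{99}

\bibitem{alon}
N.~Alon.
Covering graphs by the minimum number of equivalence relations.
\emph{Combinatorica}, 6(3):201--206, 1986.

\bibitem{babai}
L.~Babai.
Graph isomorphism in quasipolynomial time.
In \emph{Proc.\ STOC}, pages 684--697, 2016.

\bibitem{benes}
V.~E. Bene\v{s}.
\emph{Mathematical Theory of Connecting Networks and Telephone Traffic}.
Academic Press, 1965.

\bibitem{berger}
J.~M. Berger.
A note on error detection codes for asymmetric channels.
\emph{Information and Control}, 4(1):68--73, 1961.

\bibitem{cik}
L.~S. Chandran, D.~Issac, and A.~Karrenbauer.
On the parameterized complexity of biclique cover and partition.
In \emph{Proc.\ IPEC}, 2016.

\bibitem{ckppw}
M.~Cygan, S.~Kratsch, M.~Pilipczuk, M.~Pilipczuk, and M.~Wahlstr\"om.
Clique cover and graph separation: New incompressibility results.
\emph{ACM Trans.\ Comput.\ Theory}, 6(2), 2014.

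\bibitem{cpp}
M.~Cygan, M.~Pilipczuk, and M.~Pilipczuk.
Known algorithms for Edge Clique Cover are probably optimal.
\emph{SIAM J.\ Comput.}, 45(1):67--83, 2016. arXiv:1203.1754.

\bibitem{dvm}
H.~Dell and D.~van Melkebeek.
Satisfiability allows no nontrivial sparsification unless the polynomial-time hierarchy collapses.
\emph{J.\ ACM}, 61(4), 2014.

\bibitem{egp}
P.~Erd\H{o}s, A.~W. Goodman, and L.~P\'osa.
The representation of a graph by set intersections.
\emph{Canad.\ J.\ Math.}, 18:106--112, 1966.

\bibitem{fgss}
F.~V. Fomin, P.~A. Golovach, D.~Sagunov, and K.~Simonov.
Edge clique partition and cover beyond independence.
In \emph{Proc.\ ESA}, 2025. arXiv:2506.21216.

\bibitem{gw}
B.~Ganter and R.~Wille.
\emph{Formal Concept Analysis: Mathematical Foundations}.
Springer, 1999.

\bibitem{gramm}
J.~Gramm, J.~Guo, F.~H\"uffner, and R.~Niedermeier.
Data reduction and exact algorithms for clique cover.
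\emph{ACM J.\ Exp.\ Algorithmics}, 13, 2008.

\bibitem{ipz}
R.~Impagliazzo, R.~Paturi, and F.~Zane.
Which problems have strongly exponential complexity?
\emph{J.\ Comput.\ Syst.\ Sci.}, 63(4):512--530, 2001.

\bibitem{kleitman}
D.~J. Kleitman.
Extremal properties of collections of subsets containing no two sets and their union.
\emph{J.\ Combin.\ Theory Ser.\ A}, 20(3):390--392, 1976.

\bibitem{kw}
D.~J. Kleitman and K.~J. Winston.
On the number of graphs without 4-cycles.
\emph{Discrete Math.}, 41(2):167--172, 1982.

\bibitem{after-eth}
M.~Kundu, F.~Panolan, S.~Saurabh, J.~Xue, and M.~Zehavi.
After ETH: Foundations of subexponential parameterized algorithms.
arXiv:2612.03668, 2026.

\bibitem{littlestone}
N.~Littlestone.
Learning quickly when irrelevant attributes abound: A new linear-threshold algorithm.
\emph{Machine Learning}, 2(4):285--318, 1988.

\bibitem{lubell}
D.~Lubell.
A short proof of Sperner's lemma.
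\emph{J.\ Combin.\ Theory}, 1(2):299, 1966.

\bibitem{sh}
MIT Hardness Group, J.~Brunner, E.~D. Demaine, F.~Frei, T.~Gomez, M.~Hecher, J.~Li, and J.~Lynch.
ETH is dead, long live SH.
arXiv:2611.02650, 2026.

\bibitem{molter}
H.~Molter.
Running-time lower bounds under $\mathrm{FPT}\ne\mathrm{W}[1]$.
arXiv:2611.26080, 2026.

\bibitem{ning}
B.~Ning.
Kohayakawa's conjecture and clique coverings of complements of paths and cycles.
arXiv:2608.11132, 2026.

\bibitem{ps}
A.~Polishchuk and D.~A. Spielman.
Nearly-linear size holographic proofs.
In \emph{Proc.\ STOC}, pages 194--203, 1994.

\bibitem{stearns-hunt}
R.~E. Stearns and H.~B. Hunt~III.
Power indices and easier hard problems.
\emph{Math.\ Systems Theory}, 23:209--225, 1990.

\bibitem{tovey}
C.~A. Tovey.
A simplified NP-complete satisfiability problem.
\emph{Discrete Appl.\ Math.}, 8(1):85--89, 1984.

\bibitem{waksman}
A.~Waksman.
A permutation network.
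\emph{J.\ ACM}, 15(1):159--163, 1968.

\bibitem{yates}
F.~Yates.
\emph{The Design and Analysis of Factorial Experiments}.
Imperial Bureau of Soil Science, 1937.

\end{thebibliography}

\end{document}
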